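\documentclass[12pt]{amsart}
\usepackage[hmargin=1in,height=8.8in]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assump}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Optimality of reflection for L\'evy processes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
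Noba and Yamazaki proved that reflection at a barrier solves the convex singular control problem for a general L\'evy process on the line. We prove that reflection is optimal in every dimension. For a smooth, strictly convex running cost of power growth, the result covers every L\'evy process with the corresponding moment, every convex cone of control directions and every coercive sublinear controlling cost. No ellipticity and no regularity of the free boundary are assumed. The optimal strategy is the pathwise unique strong solution of a Skorokhod problem. After time zero it jumps only when a jump of the noise takes the state out of the domain of reflection. The proof of this last property rests on Gaussian noise sensitivity.

\medskip
\noindent AMS 2020 Subject Classifications: Primary 60G51, 93E20; Secondary 60H10, 90B05.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about singular control of a L\'evy process $X$ in $\R^d$. A controller chooses an adapted process $R$ of bounded variation, so that the state becomes $U=x+X+R$, and seeks to minimize
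\[
\E\Big[\int_0^\infty e^{-qt}f(U_t)\dd t+\int_{[0,\infty)}e^{-qt}c(\mathrm{d}R_t)\Big].
\]
The running cost $f$ is convex. The price $c(r)$ of a displacement $r$ is sublinear, and is infinite in forbidden directions. An inventory of several items with dependent demands is a typical example. Since the work of Bene\v{s}, Shepp and Witsenhausen \cite{BSW}, the expected answer to such problems has been to do nothing inside a waiting region and to reflect the state at its boundary.

For $d=1$ this is well understood. Processes with one-sided jumps were treated by means of scale functions in \cite{BY,Yam}. Noba and Yamazaki \cite{NY} then solved the monotone problem, with unit cost $C$, for a general L\'evy process. Their optimal barrier is determined by the equation
\begin{equation}\label{eq:NY}
\E_b\Big[\int_0^\infty e^{-qt}f'(U^b_t)\dd t\Big]=-C,
\end{equation}
where $U^b$ is the process reflected at $b$. See \cite{MO} for two-sided controls and \cite{MMO} for state-dependent costs.

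For $d\ge2$ the question is an old one even for Brownian motion. The classical constructions of obliquely reflected processes \cite{DI,LS} need regularity of the domain and of the direction of reflection, and here both come from a free boundary problem. Soner and Shreve \cite{SS} established this regularity for planar Brownian motion with $c(r)=|r|$. Regularity results for diffusions with coordinatewise costs can be found in \cite{WCM} and in the recent paper \cite{CQ}. The closest results to ours are those of Kruk \cite{Kruk}, for Brownian motion in $\R^d$ with $c(r)=|r|$, and of Dianetti and Ferrari \cite{DF}, for a class of diffusions controlled in one coordinate. They identify the optimal strategy as the solution of a \emph{modified} Skorokhod problem, in which the state is allowed to jump along segments of the free boundary. The introduction of \cite{DF} surveys the problem. For multidimensional noise with jumps, the papers \cite{KM,MR,MF} mainly study the Hamilton--Jacobi--Bellman equation in the presence of a Brownian part.

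We prove that reflection is optimal for a general L\'evy process in $\R^d$. Let $v$ be the value function and let $K=\{p:\ p\cdot r+c(r)\ge0\text{ for all }r\}$ be the gradient constraint. The right domain of reflection is
\begin{equation}\label{eq:D}
D:=\Big\{x\in\R^d:\ \lim_{h\downarrow0}\frac{\E[v(x+X_h)]-v(x)}{h}=qv(x)-f(x)\Big\}.
\end{equation}
Under Assumptions \ref{ass:cost} and \ref{ass:X}, which allow for instance $f(x)=|x|^2$ together with any square integrable $X$, we show the following.
\begin{enumerate}
\item The set $D$ lies between the waiting region and its closure, and $\nabla v$ maps it bijectively onto $K$. The inverse map satisfies a vector form of \eqref{eq:NY}. It is a homeomorphism if $X$ has no Gaussian part (Theorem \ref{thm:barrier}).
\item The Skorokhod problem in $D$, with the directions prescribed by $\nabla v$, has a pathwise unique strong solution, and this solution is the optimal strategy (Theorem \ref{thm:opt}).
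\item After time zero, the optimal strategy jumps only when a jump of $X$ takes the state out of $D$ (Theorem \ref{thm:jumps}).
\end{enumerate}
The Gaussian part may be degenerate or absent, the L\'evy measure may be finite or singular, and $K$ may be unbounded and have any number of corners. For Brownian motion, (iii) shows that the jumps permitted in \cite{Kruk} do not occur at positive times. Examples show that (iii) fails without strict convexity, and that $D$ need not be closed.

Neither the order structure used in \cite{NY} nor elliptic theory is available in this generality. Our basic tool is a two-sided estimate of the loss caused by staying idle for a short time. It gives (i) and (ii). Since $D$ need not be closed, (iii) requires a different idea. We show that resampling a fraction $\varepsilon$ of the noise changes the optimal state by $O(\varepsilon)$, as measured by the convexity of $f$. A nontrivial event on Gaussian space, by contrast, changes with probability at least of order $\sqrt\varepsilon$. For this fact we borrow the rotation argument of Kindler and O'Donnell \cite{KO}. Hence the time of a predictable jump, seen from shortly before it, would have to be asymptotically deterministic. This contradicts the analyticity in time of the heat kernel.

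Section \ref{sec:pre} sets up the problem. Section \ref{sec:barrier} describes $D$ and defines barrier strategies, and Section \ref{sec:ver} proves their optimality. Section \ref{sec:jumps} determines their jumps, and Section \ref{sec:conc} discusses what remains open. The more routine proofs are in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Problem}
Let $\bF=(\cF_t)_{t\ge0}$ be a filtration satisfying the usual conditions, and let $X$ be an $\R^d$-valued $\bF$-L\'evy process with $X_0=0$. We write
\[
X_t=\mu t+\sigma B_t+J_t .
\]
Here $B$ is a standard Brownian motion in $\R^d$, $\sigma$ is a $d\times d$ matrix, and $J$ is the compensated sum of the jumps, with L\'evy measure $\Pi$. (The mean of $X$ will be finite.) For $\delta\in[0,1]$, let $J^\delta$ be the compensated sum of the jumps of norm at most $\delta$, so that $J^0=0$.

Let $c:\R^d\to[0,\infty]$ be convex, lower semicontinuous and positively homogeneous, with $c(0)=0$. A \emph{strategy} is an adapted c\`adl\`ag process $R$ of locally bounded variation, equal to zero at negative times, for which
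\[
C_t:=\int_{[0,t]}c(\gamma_s)\dd|R|_s,\qquad \gamma:=\mathrm{d}R/\mathrm{d}|R|,
\]
is finite for all $t$. Here $|R|$ is the total variation. By Jensen's inequality,
\begin{equation}\label{eq:dom}
c(R_t-R_s)\le C_t-C_s,\qquad -\infty<s<t<\infty .
\end{equation}
By differentiation of measures, $\mathrm{d}C$ is the smallest measure with this property. In particular it is convex in $R$.

Fix $q>0$. For $x\in\R^d$, put $U_t=x+X_t+R_t$ and
\[
v_R(x):=\E\Big[\int_0^\infty e^{-qt}f(U_t)\dd t+\int_{[0,\infty)}e^{-qt}\dd C_t\Big]
=\E\int_0^\infty e^{-qt}\big(f(U_t)+qC_t\big)\dd t .
\]
The value function is $v(x):=\inf_Rv_R(x)$.

\subsection{Standing assumptions}
Fix a real number $N>1$ and write $\wt x:=1+|x|^N$. For a convex function $u$, let
\[
\omega_u(z):=\sup_{x\in\R^d}\frac{u(x+z)+u(x-z)-2u(x)}{\wt x}.
\]

\begin{assump}[Assumption on the costs]\label{ass:cost}
The function $f:\R^d\to[0,\infty)$ is strictly convex, and there are $k_1,k_2,\kappa>0$ such that
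\[
k_1|x|^N-k_2\le f(x)\le k_2\wt x,\qquad c(r)\ge\kappa|r|,\qquad x,r\in\R^d .
\]
\end{assump}

\begin{assump}[Assumption on the noise]\label{ass:X}
We have $\E|X_1|^N<\infty$, and at least one of the following holds:
\begin{itemize}
\item[(a)] $f\in C^1$ and $\int_{|z|\le1}\omega_f(z)\,\Pi(\mathrm{d}z)<\infty$;
\item[(b)] $\sigma$ is invertible.
\end{itemize}
\end{assump}

\begin{remark}
(i) Condition (a) holds for \emph{every} L\'evy measure if $\nabla f$ is locally Lipschitz with $|D^2f(x)|\le k\wt x$ a.e.\ for some $k$, because then $\omega_f(z)=O(|z|^2)$. It holds for every $f\in C^1$ if the jumps have bounded variation. Under (b), $f$ need not be differentiable. Stable processes of index $\alpha\in(1,2)$ are included by taking $N<\alpha$.

(ii) Rewards for controlling, as in \cite{NY}, can be accommodated when $c(r)+p_0\cdot r\ge\kappa|r|$ for some $p_0$. Add $p_0\cdot r$ to $c(r)$, and add $-qp_0\cdot x$ and a constant to $f(x)$. For strategies of finite expected discounted variation, this changes $v_R(x)$ by an amount independent of $R$.
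\end{remark}

The letter $M$ denotes finite constants that may change from line to line. By \cite[Theorems 25.3 and 25.18]{Sato}, we have $\int_{|z|>1}|z|^N\Pi(\mathrm{d}z)<\infty$ and $\E\sup_{s\le t}|X_s|^N<\infty$. A convex function $u$ with $0\le u\le M\wt\cdot$ satisfies
\begin{equation}\label{eq:lip}
|u(x+z)-u(x)|\le M\big(\wt x|z|+|z|^N\big).
\end{equation}
We measure the convexity of $f$ by
\[
\Theta(a,b):=f(a)+f(b)-2f\big(\tfrac{a+b}2\big).
\]
This function is continuous, nonnegative, and positive for $a\neq b$.

The next lemma collects standard facts of convex control; compare \cite{MT}. It is proved in Appendix \ref{app:basic}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Let $Y$ be an $\bF$-L\'evy process and let $R$ be a strategy with $\E C_t<\infty$ for all $t$. There is a strategy $\bar R$, adapted to the augmented filtration of $Y$, with $\bar R_t=\E[R_t\mid Y]$ and $\bar C_t\le\E[C_t\mid Y]$ for all $t$.
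\item The function $v$ does not depend on the filtered space. It is convex, $0\le v\le M\wt\cdot$, and $v(x)\le v(x+r)+c(r)$ for all $x,r$. For each $x$ there is a unique optimal strategy $R^x$. It is adapted to the augmented filtration of $X$, and is the same functional of $X$ on every space. We write $U^x=x+X+R^x$.
\item For every strategy and every finite stopping time $T$,
\begin{equation}\label{eq:dp}
v(x)\le\E\Big[\int_0^Te^{-qt}f(U_t)\dd t+\int_{[0,T]}e^{-qt}\dd C_t+e^{-qT}v(U_T)\Big],
\end{equation}
with equality for $R^x$. The conditional law of $U^x_{T+\cdot}$ given $\cF_T$ is a.s.\ the law of $U^y$ at $y=U^x_T$.
\end{enumerate}
\end{lemma}

\section{Barrier strategies}\label{sec:barrier}

\subsection{The cost of waiting}
The loss from doing nothing before time $h$ and acting optimally afterwards is
\[
A_h(x):=\E\Big[\int_0^he^{-qt}f(x+X_t)\dd t+e^{-qh}v(x+X_h)\Big]-v(x).
\]
It is continuous in $(h,x)$. The set \eqref{eq:D} equals $\{x: A_h(x)/h\to0\text{ as }h\downarrow0\}$, and so it is Borel. The following lemma compares $A_h$ with the displacement that the optimal strategy makes before time $h$.

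\begin{lemma}\label{lem:idle}
For all $x\in\R^d$ and $h>0$,
\begin{equation}\label{eq:idle}
\E\int_0^he^{-qt}\,\Theta(x+X_t,U^x_t)\dd t\ \le\ A_h(x)\ \le\ \E\int_0^he^{-qt}\big(f(x+X_t)-f(U^x_t)\big)\dd t .
\end{equation}
Consequently, for $h\le1$,
\begin{equation}\label{eq:mom}
0\le A_h(x)\le Mh\wt x,\qquad \E\int_0^h\wt{U^x_t}\dd t\le Mh\wt x .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:dp} to the strategy $R^x/2$ with $T=h$, and multiply by two. Using the convexity of $v$ and the equality in \eqref{eq:dp} for $R^x$, we get
\[
2v(x)\le v(x)+\big(v(x)+A_h(x)\big)-\E\int_0^he^{-qt}\,\Theta(x+X_t,U_t^x)\dd t .
\]
This is the lower bound. Next, with $C$ the cost process of $R^x$,
\[
e^{-qh}v(x+X_h)\le e^{-qh}\big(v(U^x_h)+c(R^x_h)\big)\le e^{-qh}v(U^x_h)+\int_{[0,h]}e^{-qt}\dd C_t .
\]
Taking expectations and using the same equality gives the upper bound. Finally, \eqref{eq:mom} follows from \eqref{eq:idle} and the bounds on $f$.
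\end{proof}

The regularity of $v$ that we need is contained in the next lemma, proved in Appendix \ref{app:reg}.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item We have $v\in C^1$ and $\int\omega_v\dd\Pi<\infty$. If $f\in C^1$, then
\[
\nabla v(x)=\rho(x):=\E\int_0^\infty e^{-qt}\nabla f(U^x_t)\dd t .
\]
\item For $|z|\le1$ we have $\omega_v(\sigma z)\le M|z|^2$, and
\begin{equation}\label{eq:gauss}
v(x+\sigma z)+v(x-\sigma z)-2v(x)\le M\big(\E[v(x+\sigma B_{|z|^2})]-v(x)\big).
\end{equation}
\item For $\varepsilon,\delta\in[0,1]$, put $\eta(\varepsilon,\delta):=\varepsilon+\int_{|z|\le\delta}\omega_v\dd\Pi$. With $M$ independent of $\varepsilon$ and $\delta$,
\[
\E\big[v(x+\sqrt\varepsilon\,\sigma B_h+J^\delta_h)\big]-v(x)\le M\eta(\varepsilon,\delta)\,h\,\wt x,\qquad h\le1 .
\]
\item There is a continuous function $g$ such that, locally uniformly in $x$ as $h\downarrow0$,
\begin{equation}\label{eq:exp}
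A_h(x)=hg(x)+\E[v(x+\sigma B_h)]-v(x)+o(h).
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{The optimal barrier}
Define
\[
K:=\{p:\ p\cdot r+c(r)\ge0\text{ for all }r\},\qquad
\Lambda(p):=\{r:\ p\cdot r+c(r)=0\},\quad p\in K .
\]
The set $K$ is closed and convex, with $0$ in its interior, and $c(r)=\sup_{p\in K}(-p\cdot r)$. Thus $\Lambda(p)$ is the cone of inward normals to $K$ at $p$. It is $\{0\}$ exactly when $p\in\operatorname{int}K$. The inequality $v(x)\le v(x+r)+c(r)$ implies $\nabla v\in K$. The \emph{waiting region} is the open set
\[
\cW:=\{x:\nabla v(x)\in\operatorname{int}K\}.
\]

\begin{theorem}\label{thm:barrier}
\begin{enumerate}
\item The map $\nabla v$ is a bijection from $D$ onto $K$. Its inverse $b^*:K\to D$ is Borel and bounded on bounded sets, and
\begin{equation}\label{eq:fibre}
\{x\in\R^d:\nabla v(x)=p\}=b^*(p)-\Lambda(p),\qquad p\in K .
\end{equation}
If $f\in C^1$, then $\rho(b^*(p))=p$ for all $p\in K$.
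\item With $\Gamma:=b^*\circ\nabla v$, we have $U^x_0=\Gamma(x)$. Almost surely, $U^x_t\in D$ for all $t\ge0$.
\item We have $\cW\subset D\subset\overline{\cW}$.
\item If $\sigma=0$, then $D$ is closed. Whenever $D$ is closed, $b^*$ is a homeomorphism from $K$ onto $\overline\cW$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1.} By Blumenthal's law, $U^x_0$ is deterministic. Denote it by $\Gamma(x)$; Step 2 shows that this agrees with the definition in (ii). Right-continuity, \eqref{eq:idle} and Fatou's lemma give
\[
\Theta(x,\Gamma(x))\le\liminf_{h\downarrow0}\frac{A_h(x)}h\le\limsup_{h\downarrow0}\frac{A_h(x)}h\le f(x)-f(\Gamma(x)).
\]
Hence $x\in D$ if and only if $\Gamma(x)=x$. By Lemma \ref{lem:basic}(iii), $\Gamma(U^x_T)=U^x_T$ a.s.\ for every finite stopping time $T$. The optional section theorem \cite[IV.84]{DM} now shows that a.s.\ $U^x_t\in D$ for all $t$. In particular $\Gamma(x)\in D$.

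\emph{Step 2.} We claim that
\begin{equation}\label{eq:ray}
r\in\Lambda(\nabla v(y))\iff v(y-r)=v(y)+c(r)\ \Longrightarrow\ \nabla v(y-r)=\nabla v(y).
\end{equation}
Put $p=\nabla v(y)$. If $r\in\Lambda(p)$, convexity gives $v(y-r)\ge v(y)-p\cdot r=v(y)+c(r)$, and the opposite inequality always holds. Conversely, if equality holds, then $y$ minimizes $v(\cdot)-v(\cdot-r)$, so the two gradients agree. A convex function is affine between two points with the same gradient, so $c(r)=-p\cdot r$. This proves the claim.

The equality in \eqref{eq:dp} at $T=0$ reads $v(x)=c(\Gamma(x)-x)+v(\Gamma(x))$. Therefore $\nabla v(\Gamma(x))=\nabla v(x)$ and $\Gamma(x)-x\in\Lambda(\nabla v(x))$. Using the strategy $(R^x+R^y)/2$ from the point $(x+y)/2$, we also obtain
\[
\E\int_0^\infty e^{-qt}\,\Theta(U^x_t,U^y_t)\dd t\le v(x)+v(y)-2v\big(\tfrac{x+y}2\big).
\]
If $\nabla v(x)=\nabla v(y)$, the right side vanishes, so $U^x=U^y$ and $\Gamma(x)=\Gamma(y)$. Thus $\nabla v$ is a bijection from $D$ onto $\nabla v(\R^d)$, its inverse $b^*$ satisfies $\Gamma=b^*\circ\nabla v$, and \eqref{eq:fibre} holds for $p\in\nabla v(\R^d)$. The inverse of a continuous injection on a Borel set is Borel.

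\emph{Step 3.} We show that $\nabla v(\R^d)=K$. For $p\in K$ we have $C_t\ge-p\cdot R_t$. Since $f$ is superlinear, there is $M_p<\infty$ with
\[
v(x)\ge\E\int_0^\infty e^{-qt}\big(f(U^x_t)-qp\cdot(U^x_t-x-X_t)\big)\dd t\ge p\cdot x-M_p,\qquad x\in\R^d.
\]
If $p\in\operatorname{int}K$, apply this at the vertices of a small cube centred at $p$. It follows that $v(x)-p\cdot x\to\infty$ as $|x|\to\infty$, so $p\in\nabla v(\R^d)$.

Next let $y=b^*(p)$. Convexity gives $\E[v(y+X_h)]\ge v(y)+h\mu\cdot p$ and $v(y)\le v(0)+p\cdot y$. By \eqref{eq:D},
\[
f(y)\le qv(0)+qp\cdot y-\mu\cdot p .
\]
Hence $b^*$ is bounded on bounded sets. Since $\nabla v$ is continuous, its range is closed, and so it equals $K$. Together with Lemma \ref{lem:reg}(i), this proves (i) and (ii).

\emph{Step 4.} By \eqref{eq:fibre}, $\cW\subset D$. Let $p\in K$. For $s\in(0,1)$ the point $b^*(sp)$ lies in $\cW$. Any of its limit points as $s\uparrow1$ has gradient $p$, so it has the form $b^*(p)-r$ with $r\in\Lambda(p)$. Monotonicity of $\nabla v$ gives $p\cdot(b^*(sp)-b^*(p))\le0$. In the limit, $c(r)=-p\cdot r\le0$, so $r=0$. This proves (iii).

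If $\sigma=0$, then $D=\{g=0\}$ by \eqref{eq:exp}, which is closed. If $D$ is closed, then $b^*$ is locally bounded with a closed graph, and is therefore continuous.
\end{proof}

\begin{definition}\label{def:barrier}
A \emph{barrier strategy} from $x$ is an adapted c\`adl\`ag process $R$ of locally bounded variation, with $R_{0-}=0$, that solves the following Skorokhod problem for $U=x+X+R$. Almost surely,
\begin{itemize}
\item[(B1)] $U_t\in D$ for all $t\ge0$;
\item[(B2)] $\gamma_t\in\Lambda(\nabla v(U_t))$ for $\mathrm{d}|R|$-a.e.\ $t\ge0$.
\end{itemize}
\end{definition}

No integrability is required. Condition (B2) makes $C_t$ finite, so $R$ is a strategy. It also forces $\mathrm{d}|R|$ to be carried by the times at which $U_t\in D\setminus\cW\subset\partial\cW$.

\begin{example}
For $c(r)=|r|$, the direction of reflection is $-\nabla v$. For the monotone problem, let $c(r)=\sum_ic_ir_i$ on $[0,\infty)^d$ and $c=\infty$ elsewhere. Then (B2) says that each $R^i$ is nondecreasing and grows only where $\partial_iv=-c_i$. If moreover $d=1$, then $K=[-c_1,\infty)$ and $D=[b^*(-c_1),\infty)$. The identity $\rho(b^*(p))=p$ at $p=-c_1$ is then equation \eqref{eq:NY}.
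\end{example}

With a Gaussian part, $D$ can be strictly smaller than $\overline\cW$.

\begin{example}\label{ex:notclosed}
Let $d=2$, $X=B$ and $f(x)=|x|^2$. Choose $c$ so that $K=\{p:\sum_j2^{-j}|e_j\cdot p|\le1\}$, where $(e_j)$ is dense in the unit circle. Then $K$ is compact and its corners are dense in $\partial K$. We claim that $D$ is not closed. Thus there are points of $\partial\cW$ from which the optimal strategy starts with a jump.

Suppose that $D$ is closed. Then $b^*$ is continuous and $D$ is compact. At a corner $p$, the cone $b^*(p)-\Lambda(p)$ has nonempty interior and $v$ is affine on it. In its interior, $f-qv=\lim A_h/h\ge0$. By continuity, $f\ge qv$ at $b^*(p)$, and hence on all of $b^*(\partial K)$. By \eqref{eq:D} and \eqref{eq:gauss},
\[
v(y+z)+v(y-z)-2v(y)=o(|z|^2),\qquad y\in b^*(\partial K).
\]
Every $x\notin D$ equals $y-r$ for such a $y$, with $v(x)=v(y)+c(r)$ and $v(x\pm z)\le v(y\pm z)+c(r)$. So the same estimate holds at $x$. A continuous function of one variable whose second symmetric derivative vanishes everywhere is affine (Schwarz's theorem). Hence $v$ is affine on every segment outside $D$, and $\nabla v$ is constant outside a large disc. This is impossible, because the set \eqref{eq:fibre} is unbounded for every $p\in\partial K$.
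\end{example}

\section{Verification of optimality}\label{sec:ver}

The following theorem and Theorem \ref{thm:jumps} together form our main result.

\begin{theorem}\label{thm:opt}
Under Assumptions \ref{ass:cost} and \ref{ass:X}, for every $x\in\R^d$ there is exactly one barrier strategy from $x$, up to indistinguishability. It is adapted to the augmented filtration of $X$, and it is the optimal strategy $R^x$.
\end{theorem}

Let $\cL$ be the generator of $X$, acting on smooth functions. Since $v$ need not be twice differentiable, we use the following approximation.

\begin{lemma}\label{lem:smooth}
There are smooth convex functions $v_k$ with $0\le v_k\le M\wt\cdot$ such that $v_k\to v$ and $\nabla v_k\to\nabla v$ locally uniformly. The functions $G_k:=(\cL-q)v_k+f$ are locally bounded uniformly in $k$, and $G_k\to0$ at every point of $D$.
\end{lemma}

\begin{proof}
Put $v^h:=h^{-1}\int_0^he^{-qt}\E[v(\cdot+X_t)]\dd t$, and let $\phi_\epsilon$ be a standard mollifier. Dynkin's formula for $\phi_\epsilon*v$ gives $(\cL-q)(\phi_\epsilon*v^h)=\phi_\epsilon*H_h$, where
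\[
H_h:=\frac{e^{-qh}\E[v(\cdot+X_h)]-v}{h}=\frac{A_h}h-\frac1h\,\E\int_0^he^{-qt}f(\cdot+X_t)\dd t .
\]
The function $H_h$ is continuous, is bounded by $M\wt\cdot$ for $h\le1$ by \eqref{eq:mom}, and tends to $-f$ on $D$ as $h\downarrow0$. Take $h=1/k$, choose $\epsilon\le1/k$ so that $|\phi_\epsilon*H_h-H_h|\le1/k$ on the ball of radius $k$, and set $v_k:=\phi_\epsilon*v^h$. These convex functions converge pointwise to the $C^1$ function $v$. Hence they and their gradients converge locally uniformly \cite[Theorems 10.8 and 25.7]{Rock}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Let $R$ be any strategy satisfying (B1). Let $\hat U_t:=U_t-\Delta R_t$, so that $\hat U_0=x$ and $\hat U_t=U_{t-}+\Delta X_t$ for $t>0$. Writing $R^{\mathrm c}$ and $C^{\mathrm c}$ for the continuous parts, define
\[
L_t:=C^{\mathrm c}_t+\int_0^t\nabla v(U_s)\cdot\mathrm{d}R^{\mathrm c}_s+\sum_{0\le s\le t}\big(c(\Delta R_s)+v(U_s)-v(\hat U_s)\big),\qquad L_{0-}:=0 .
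\]
This process is nondecreasing, because $\nabla v\in K$ and $v(y-r)\le v(y)+c(r)$. By \eqref{eq:ray}, it vanishes identically if and only if (B2) holds.

Let $T=T_n:=n\wedge\inf\{t\ge0:|U_t|+C_t>n\}$. Apply It\^o's formula to $e^{-qt}v_k(U_t)$ on $[0,T]$, and remove the jump of $R$ at $T$ from both sides. The stochastic integrals are martingales up to $T$, since $|U_{t-}|\le n$ on $(0,T]$ and $\int_{|z|>1}|z|^N\Pi(\mathrm{d}z)<\infty$. We obtain
\begin{align*}
\E[e^{-qT}v_k(\hat U_T)]-v_k(x)=\E\Big[&\int_0^Te^{-qt}(G_k-f)(U_t)\dd t+\int_0^Te^{-qt}\nabla v_k(U_t)\cdot\mathrm{d}R^{\mathrm c}_t\\
&+\sum_{0\le t<T}e^{-qt}\big(v_k(U_t)-v_k(\hat U_t)\big)\Big].
\end{align*}
On $[0,T)$, the processes $U$ and $\hat U$ are bounded, and the variation of $R$ is at most $n/\kappa$. Also $|\hat U_T|\le|x|+n+2\sup_{t\le n}|X_t|$. By Lemma \ref{lem:smooth}, (B1) and dominated convergence, letting $k\to\infty$ gives
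\begin{equation}\label{eq:ver}
\E\Big[\int_0^Te^{-qt}f(U_t)\dd t+\int_{[0,T)}e^{-qt}\dd C_t+e^{-qT}v(\hat U_T)\Big]=v(x)+\E\int_{[0,T)}e^{-qt}\dd L_t .
\end{equation}

The strategy $R^x$ satisfies (B1) by Theorem \ref{thm:barrier}(ii). Since $v(\hat U_T)\le v(U_T)+\Delta C_T$, the equality in \eqref{eq:dp} shows that for $R^x$ the left side of \eqref{eq:ver} is at most $v(x)$. As $T_n\uparrow\infty$, it follows that $L\equiv0$. So $R^x$ is a barrier strategy.

Conversely, let $R$ be a barrier strategy. Then $L\equiv0$. Dropping the nonnegative term $v(\hat U_T)$ in \eqref{eq:ver} and letting $n\to\infty$ gives $v_R(x)\le v(x)$. By Lemma \ref{lem:basic}(ii), $R=R^x$.
\end{proof}

\section{Jumps of the optimal strategy}\label{sec:jumps}

By (B1), (B2) and \eqref{eq:ray}, almost surely
\begin{equation}\label{eq:jump}
U^x_t=\Gamma(U^x_{t-}+\Delta X_t),\qquad t>0 .
\end{equation}
This still allows the state to approach a point of $\overline\cW\setminus D$ and to jump from there while $X$ is continuous. Such points can exist, by Example \ref{ex:notclosed}. We now show that they are never reached in this way.

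\begin{theorem}\label{thm:jumps}
Under Assumptions \ref{ass:cost} and \ref{ass:X}, for every $x\in\R^d$, almost surely $U^x_{t-}\in D$ for all $t>0$. Hence $R^x$ jumps at a time $t>0$ if and only if $\Delta X_t\ne0$ and $U^x_{t-}+\Delta X_t\notin D$. In particular, if $X$ is a possibly degenerate Brownian motion with drift, then $R^x$ is continuous after time zero.
\end{theorem}

For $\sigma=0$ this follows from Theorem \ref{thm:barrier}(iv). The rest of the section treats the general case.

\subsection{Resampling the noise}
For $\varepsilon,\delta\in[0,1]$, let $Y,\xi,\xi'$ be independent L\'evy processes with
\begin{equation}\label{eq:split}
Y\overset{\rm law}=\big(\mu t+\sqrt{1-\varepsilon}\,\sigma B_t+J_t-J^\delta_t\big)_{t\ge0},\qquad
\xi\overset{\rm law}=\xi'\overset{\rm law}=\sqrt\varepsilon\,\sigma B+J^\delta .
\end{equation}
Both $Y+\xi$ and $Y+\xi'$ are copies of $X$.

\begin{lemma}\label{lem:resample}
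Let $U$ and $U'$ be the optimally controlled processes from $x$ driven by $Y+\xi$ and $Y+\xi'$. For every bounded set $E\subset\R^d$ there is $M$, independent of $\varepsilon$ and $\delta$, such that
\[
\limsup_{h\downarrow0}\ \sup_{x\in E}\ \frac1h\,\E\int_0^h\Theta(U_t,U'_t)\dd t\le M\eta(\varepsilon,\delta).
\]
\end{lemma}

\begin{proof}
We work in the augmented filtration of $(Y,\xi,\xi')$. Let $x\in E$ and $h\le1/2$. By \eqref{eq:mom}, there is $s\in[h,2h]$ with $\E\wt{U_s}\le M$. Let $R$ be the strategy that produces $U$, and let $\bar R$ be its projection on $Y$ from Lemma \ref{lem:basic}(i). Since $\xi$ is centred,
\[
\bar U_t:=x+Y_t+\bar R_t=\E[U_t\mid Y]=\E[U'_t\mid Y].
\]
Use $\bar R$ as a strategy for the noise $Y+\xi'$. The resulting state is $\bar U+\xi'$, and the expected controlling cost on $[0,s]$ is at most that of $R$. Comparing the inequality \eqref{eq:dp} for $\bar R$ with the equality for $R$, we get
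\begin{align*}
\E\int_0^se^{-qt}\big(f(U_t)-f(\bar U_t+\xi'_t)\big)\dd t
&\le e^{-qs}\,\E\big[v(\bar U_s+\xi'_s)-v(U_s)\big]\\
&\le e^{-qs}\,\E\big[v(\bar U_s+\xi'_s)-v(\bar U_s)\big]\le M\eta(\varepsilon,\delta)h .
\end{align*}
The second step is Jensen's inequality. The third uses Lemma \ref{lem:reg}(iii), the independence of $\xi'$ and $\bar U$, and $\E\wt{\bar U_s}\le\E\wt{U_s}$. By \eqref{eq:lip} and \eqref{eq:mom}, uniformly in $x\in E$,
\[
\E\int_0^s|f(\bar U_t+\xi'_t)-f(\bar U_t)|\dd t\le M\int_0^{2h}\big(\E\wt{U_t}\,\E|\xi_t|+\E|\xi_t|^N\big)\dd t=o(h).
\]
Finally, $\bar U_t$ is the conditional expectation of $(U_t+U'_t)/2$ given $Y$. Hence, for a.e.\ $t$,
\[
0\le\E\,\Theta(U_t,U'_t)\le2\,\E[f(U_t)-f(\bar U_t)].
\]
The three estimates together prove the lemma.
\end{proof}

The bound is linear in $\varepsilon$. This rules out a random choice between two separated positions on a short time scale.

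\begin{lemma}\label{lem:zeroone}
Let $(x_n)$ be bounded, $0<h_n\to0$ and $a\ne b$. Suppose that for each $s\in(0,1)$ the distance from $U^{x_n}_{sh_n}$ to $\{a,b\}$ tends to zero in probability. Let $\pi_n(s)$ be the probability that $U^{x_n}_{sh_n}$ is closer to $b$ than to $a$. Then
\[
\int_0^1\pi_n(s)(1-\pi_n(s))\dd s\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $I_n(s,X)$ be the indicator of the event in question, regarded as a functional of the driving path. For two copies $X',X''$ of $X$ on one probability space, put
\[
\mathsf d(X',X''):=\limsup_{n\to\infty}\int_0^1\bP\big(I_n(s,X')\ne I_n(s,X'')\big)\dd s .
\]
This quantity depends only on the joint law, and it satisfies the triangle inequality. When the indicators differ, then outside an event of vanishing probability one state is near $a$ and the other is near $b$. Since $\Theta(a,b)>0$, Lemma \ref{lem:resample} gives
\begin{equation}\label{eq:ns}
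\mathsf d(Y+\xi,Y+\xi')\le M\eta(\varepsilon,\delta).
\end{equation}
Let $(\tilde B,\tilde J)$ be an independent copy of $(B,J)$. We pass from $X$ to $\tilde X_t:=\mu t+\sigma\tilde B_t+\tilde J_t$ in three stages.

First we rotate the Brownian motion, as in \cite{KO}. Let $\theta=\pi/(2k)$ and
\[
X^{(j)}_t:=\mu t+\sigma\big(\cos(j\theta)B_t+\sin(j\theta)\tilde B_t\big)+J_t,\qquad j=0,\dots,k .
\]
Each pair $(X^{(j)},X^{(j+1)})$ has the law of $(Y+\xi,Y+\xi')$ in \eqref{eq:split}, with $\delta=0$ and $\varepsilon=1-\cos\theta\le\theta^2/2$. Hence $\mathsf d(X,X^{(k)})\le Mk\theta^2$. The process $X^{(k)}$ does not depend on $k$, so letting $k\to\infty$ shows that this distance is zero.

Second, we replace $J^\delta$ by $\tilde J^\delta$ for some $\delta\in(0,1]$. By \eqref{eq:ns}, this moves the process a $\mathsf d$-distance of at most $M\eta(0,\delta)$.

Third, we replace $J-J^\delta$ by $\tilde J-\tilde J^\delta$. With probability tending to one, neither of these processes jumps on $[0,2h_n]$. In that case the two driving paths agree on $[0,2h_n]$, and so the indicators agree a.s. This stage therefore has distance zero.

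Letting $\delta\downarrow0$ gives $\mathsf d(X,\tilde X)=0$. By independence, $\bP(I_n(s,X)\ne I_n(s,\tilde X))=2\pi_n(s)(1-\pi_n(s))$.
\end{proof}

\subsection{Continuation in time}
The next lemma will exclude a move after a deterministic short delay.

\begin{lemma}\label{lem:analytic}
Let $x_n\to a$ and $0<h_n\to0$. If $A_{sh_n}(x_n)/h_n\to0$ for every $s\in(0,1)$, then the same holds for every $s>0$.
\end{lemma}

\begin{proof}
The functions
\[
\varphi_n(z):=\frac{v(x_n+\sqrt{h_n}\,\sigma z)+v(x_n-\sqrt{h_n}\,\sigma z)-2v(x_n)}{2h_n}
\]
are convex and satisfy $0\le\varphi_n(z)\le M|z|^2\wt z$. For $h_n|z|^2\le1$ this follows from Lemma \ref{lem:reg}(ii), and otherwise from the growth of $v$. Every subsequence therefore has a further subsequence along which $\varphi_n$ converges locally uniformly to a function $\varphi$ of polynomial growth. Along it, \eqref{eq:exp} and Brownian scaling and symmetry give, for every $s>0$,
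\[
\frac{A_{sh_n}(x_n)}{h_n}\longrightarrow sg(a)+(2\pi s)^{-d/2}\int_{\R^d}\varphi(z)e^{-|z|^2/(2s)}\dd z .
\]
The right side extends holomorphically to $\{\operatorname{Re}s>0\}$ and vanishes on $(0,1)$. Hence it vanishes identically.
\end{proof}

\subsection{Absence of predictable jumps}
\begin{proof}[Proof of Theorem \ref{thm:jumps}]
By \eqref{eq:jump}, it is enough to prove the first assertion. Write $U=U^x$, and suppose that the predictable set $\{t>0:U_{t-}\notin D\}$ is not evanescent. The predictable section theorem \cite[IV.85]{DM} gives a predictable time $\tau>0$ such that $\bP(\tau<\infty)>0$ and $U_{\tau-}\notin D$ on $\{\tau<\infty\}$. A L\'evy process a.s.\ does not jump at a predictable time. So on $\{\tau<\infty\}$,
\[
U_\tau=\Gamma(U_{\tau-})\ne U_{\tau-}.
\]
In particular $Z:=(\tau,U_{\tau-},U_\tau)$, set to a cemetery value on $\{\tau=\infty\}$, is $\cF_{\tau-}$-measurable.

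\emph{Step 1: conditioning just before $\tau$.} Choose bounded stopping times $T_n<\tau$ increasing to $\tau$. Then $\bigvee_n\cF_{T_n}=\cF_{\tau-}$. On $\{\tau<\infty\}$ put
\[
O_j:=1\wedge\Big(\sup_{(\tau-1/j)^+\le t<\tau}|U_t-U_{\tau-}|+\sup_{\tau\le t\le\tau+1/j}|U_t-U_\tau|\Big),
\]
and put $O_j:=0$ elsewhere. Then $O_j\downarrow0$. Let $Q_n$ be a regular conditional law of $(\tau,U)$ given $\cF_{T_n}$. For an outcome $\omega\in\{\tau<\infty\}$, write
\[
t_n=T_n(\omega),\qquad x_n=U_{T_n}(\omega),\qquad (t_*,a,b)=Z(\omega).
\]
For almost every such $\omega$, the laws $Q_n=Q_n(\omega,\cdot)$ have these properties:
\begin{enumerate}
\item under $Q_n$, we have $\tau>t_n$, and $U_{t_n+\cdot}$ has the law of $U^{x_n}$;
\item the law of $Z$ under $Q_n$ converges weakly to the point mass at $(t_*,a,b)$;
\item $\lim_j\limsup_n\E^{Q_n}[O_j]=0$.
\end{enumerate}
Property (i) comes from Lemma \ref{lem:basic}(iii). Properties (ii) and (iii) follow from martingale convergence, applied to a countable convergence-determining family of functions of $Z$ and to the variables $O_j$. Fix such an $\omega$. Then $t_n\to t_*$, $x_n\to a$ and $a\ne b$.

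Let $h_n$ be a median of $\tau-t_n$ under $Q_n$. By (i) and (ii), $0<h_n\to0$. The distribution functions $F_n(s):=Q_n(\tau\le t_n+sh_n)$ satisfy
\begin{equation}\label{eq:median}
F_n(s)\le\tfrac12\quad(s<1),\qquad F_n(s)\ge\tfrac12\quad(s\ge1).
\end{equation}
For each $s>0$, we have $t_n+sh_n-\tau\to0$ in $Q_n$-probability. Hence (ii) and (iii) give
\begin{equation}\label{eq:step}
U_{t_n+sh_n}-a\,1_{\{\tau>t_n+sh_n\}}-b\,1_{\{\tau\le t_n+sh_n\}}\longrightarrow0\quad\text{in $Q_n$-probability}.
\end{equation}

\emph{Step 2: the jump does not come before its median.} By (i) and \eqref{eq:step}, Lemma \ref{lem:zeroone} applies, and $\pi_n(s)-F_n(s)\to0$ for each $s$. For $s<1$, monotonicity and \eqref{eq:median} give
\[
\tfrac12(1-s)F_n(s)\le\int_s^1F_n(u)(1-F_n(u))\dd u\longrightarrow0 .
\]
Thus $U^{x_n}_{sh_n}\to a$ in probability for every $s\in(0,1)$.

\emph{Step 3: the contradiction.} By Step 2, the upper bound in \eqref{eq:idle} and Fatou's lemma, $A_{sh_n}(x_n)/h_n\to0$ for every $s\in(0,1)$. Lemma \ref{lem:analytic} then gives $A_{2h_n}(x_n)/h_n\to0$. On the other hand, the lower bound in \eqref{eq:idle}, together with \eqref{eq:median} and \eqref{eq:step}, gives
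\[
\liminf_{n\to\infty}\frac{A_{2h_n}(x_n)}{h_n}\ge\int_1^2\liminf_{n\to\infty}\E\,\Theta\big(x_n+X_{sh_n},U^{x_n}_{sh_n}\big)\dd s\ge\tfrac12\Theta(a,b)>0 .
\]
This contradiction completes the proof.
\end{proof}

On the line, convexity of $f$ suffices for the result of \cite{NY}. In the plane, strict convexity cannot be weakened to convexity in Theorem \ref{thm:jumps}.

\begin{example}\label{ex:strict}
Let $F$ be the convex conjugate of
\[
\psi(z)=\tfrac12|z|^2+\max\big\{z_2+2(z_1^+)^2,\ -z_2+2(z_1^-)^2\big\},\qquad z\in\R^2 .
\]
Then $F$ is convex, grows quadratically and has a Lipschitz gradient. We have $\nabla\psi(z_1,0)=(5z_1,\operatorname{sgn}z_1)$ for $z_1\ne0$, and $\partial\psi(0)=\{0\}\times[-1,1]$. So for $x_1\ne0$, the only minimizer of $F(x_1,\cdot)$ is $\operatorname{sgn}x_1$.

Let $f(x)=F(x)-qx_2+k$, with a constant $k$ that makes $f$ nonnegative. Let $c(r)=r_2$ on $\{0\}\times[0,\infty)$ and $c=\infty$ elsewhere. Take $X_t=(t,0)$ and $x=(-1,-1)$. All our assumptions hold except strict convexity. Up to a constant, the cost of a strategy is $\E\int_0^\infty e^{-qt}F(U_t)\dd t$. The unique optimal strategy is therefore $R_t=(0,2)1_{\{t\ge1\}}$, which jumps although $X$ is continuous.
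\end{example}

\section{Concluding remark}\label{sec:conc}

Theorems \ref{thm:barrier}--\ref{thm:jumps} show that the optimality of reflection depends neither on the dimension nor on any smoothing effect of the noise. They also give strong existence and pathwise uniqueness for obliquely reflected L\'evy processes in domains that may be very irregular.

Some questions remain. Unlike \eqref{eq:NY}, our description of the barrier involves the value function, and we do not obtain a closed formula for it. We make no claim about the smoothness of $\partial\cW$. In view of Example \ref{ex:notclosed}, it would be interesting to characterize the pairs $(\sigma,K)$ for which $D$ is always closed. Finally, Example \ref{ex:strict} shows why strict convexity is assumed, but we do not know whether conditions (a) and (b) of Assumption \ref{ass:X} can both be dropped.

\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{lem:basic}}\label{app:basic}
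We use the following observation twice. Suppose that a finite adapted pair $(R_t,C_t)$, defined for rational $t$ and zero for $t<0$, satisfies \eqref{eq:dom}. Then $\kappa|R_t-R_s|\le C_t-C_s$, so right limits exist. They satisfy \eqref{eq:dom} by lower semicontinuity. They thus define a strategy whose cost process is at most the right limit of $C$.

(i) The increments of $Y$ after $t$ are independent of $\cF_t$. Hence $\E[R_t\mid Y]$ and $\E[C_t\mid Y]$ depend only on the path of $Y$ up to $t$. By Jensen's inequality they satisfy \eqref{eq:dom} at rational times. Take right limits. Dominated convergence identifies these with the conditional expectations at every $t$.

(ii) Part (i) with $Y=X$ and Jensen's inequality show that it suffices to minimize over strategies adapted to $X$. So $v$ does not depend on the space. Convexity follows from the joint convexity of $v_R(x)$ in $(x,R)$. The growth bound follows by taking $R=0$, and $v(x)\le v(x+r)+c(r)$ follows by adding an initial jump.

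Let $(R^n)$ be a minimizing sequence adapted to $X$. For each $t$, the pairs $(R^n_t,C^n_t)$ are bounded in $L^1$. By Koml\'os' theorem \cite{Kom}, an $L^1$-bounded sequence has a subsequence all of whose further subsequences converge a.s., in the Ces\`aro sense, to the same integrable limit. By a diagonal argument, we may assume that the Ces\`aro means converge a.s.\ at every rational time. The limits satisfy \eqref{eq:dom}; let $(R,C')$ be their right limits. By \eqref{eq:dom}, the means converge to $(R_t,C'_t)$ at every continuity point $t$ of $C'$. Convexity and Fatou's lemma give $v_R(x)\le v(x)$.

If two strategies are optimal, averaging them gives $\E\int_0^\infty e^{-qt}\Theta(U_t,U'_t)\dd t=0$. By right-continuity they are indistinguishable. The functional of $X$ constructed on the canonical space is optimal on every space, and so it is the optimal strategy there.

(iii) If $v_R$ is finite at one point, then it is finite everywhere by Assumption \ref{ass:cost}. Being convex, it is then continuous. So for $\epsilon>0$ there are a countable Borel partition $(E_j)$ of $\R^d$ and points $y_j$ such that $v_{R^{y_j}}\le v+\epsilon$ on $E_j$. Follow $R$ on $[0,T]$. On $\{U_T\in E_j\}$, continue with $R^{y_j}$ driven by $X_{T+\cdot}-X_T$. Letting $\epsilon\downarrow0$ gives \eqref{eq:dp}.

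Now take $R=R^x$, and consider a regular conditional law of $(X_{T+\cdot}-X_T,R_{T+\cdot}-R_T)$ given $\cF_T$. Almost surely, under this law the first component is a copy of $X$ whose future increments are independent of the past of both components. Indeed, this property is expressed by countably many identities, each of which follows from the strong Markov property of $X$. So the second component is a strategy, and its conditional cost from $U_T$ is at least $v(U_T)$. It follows that $v(x)=v_R(x)$ is at least the right side of \eqref{eq:dp}. Hence equality holds, and the conditional strategy is a.s.\ optimal. Part (ii) identifies its law. \qed

\subsection{Proof of Lemma \ref{lem:reg}}\label{app:reg}
We start with (ii). For $h\le1$, \eqref{eq:mom} gives $\E[v(y+X_h)]\le v(y)+Mh\wt y$. Take $y=x-\mu h$, remove $J_h$ by Jensen's inequality and use \eqref{eq:lip}. This gives
\begin{equation}\label{eq:heat}
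\E[v(x+\sigma B_h)]-v(x)\le Mh\wt x .
\end{equation}
The function $u(z):=v(x+\sigma z)+v(x-\sigma z)-2v(x)$ is convex and nonnegative. So $u(z)$ is at most the average of $u$ over the ball with centre $z$ and radius $|z|$. On this ball the density of $B_{|z|^2}$ is at least a constant times $|z|^{-d}$. Thus $u(z)\le M\E[u(B_{|z|^2})]$, which is \eqref{eq:gauss}. Together with \eqref{eq:heat}, this proves (ii).

(i) We always have $\omega_v(z)\le M\wt z$, which is $\Pi$-integrable away from the origin. Under (b), part (ii) gives $\omega_v(z)=O(|z|^2)$ near the origin. Hence $\omega_v$ is $\Pi$-integrable and $v$ is differentiable. In general, using $R^x$ from the point $x+z$ gives
\begin{equation}\label{eq:touch}
v(x+z)-v(x)\le\E\int_0^\infty e^{-qt}\big(f(U^x_t+z)-f(U^x_t)\big)\dd t .
\end{equation}
Assumption \ref{ass:cost} yields $\E\int_0^\infty e^{-qt}\wt{U^x_t}\dd t\le M\wt x$. Adding \eqref{eq:touch} for $z$ and $-z$, we get $\omega_v\le M\omega_f$, which settles integrability under (a). If $f\in C^1$, then by \eqref{eq:lip} and dominated convergence the right side of \eqref{eq:touch} is $\rho(x)\cdot z+o(|z|)$. So $\rho(x)$ is the only subgradient of $v$ at $x$. A differentiable convex function is $C^1$.

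(iii) and (iv). By convexity,
\[
0\le v(x+z)-v(x)-\nabla v(x)\cdot z\le\wt x\,\omega_v(z).
\]
Let $\mathcal Iv(x)$ be the $\Pi$-integral of the middle expression, and let $\mathcal I^\delta v(x)$ be its integral over $\{|z|\le\delta\}$. By (i) and dominated convergence, both functions are continuous and bounded by $M\wt\cdot$. We have Dynkin's formulas
\begin{align*}
\E[v(y+J^\delta_h)]-v(y)&=\int_0^h\E\big[\mathcal I^\delta v(y+J^\delta_t)\big]\dd t,\\
\E[v(y+\mu h+J_h)]-v(y)&=\int_0^h\E\big[(\mu\cdot\nabla v+\mathcal Iv)(y+\mu t+J_t)\big]\dd t .
\end{align*}
They hold for mollifications of $v$ by It\^o's formula. They pass to $v$ by dominated convergence, because the operators commute with mollification.

In the first formula put $y=x+\sqrt\varepsilon\,\sigma B_h$ and take expectations. Jensen's inequality gives $\E|J^\delta_t|^N\le\E|J_1|^N$ for $t\le1$, so the result is at most $Mh\wt x\int_{|z|\le\delta}\omega_v\dd\Pi$. Adding \eqref{eq:heat} at time $\varepsilon h$ proves (iii).

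In the second formula put $y=x+\sigma B_h$ and take expectations. Locally uniformly in $x$,
\[
\E[v(x+X_h)]-\E[v(x+\sigma B_h)]=h(\mu\cdot\nabla v+\mathcal Iv)(x)+o(h).
\]
This gives \eqref{eq:exp} with $g:=f-qv+\mu\cdot\nabla v+\mathcal Iv$. \qed

\end{document}
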